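# Minimizers of the Skyrme energy in degree two and in infinitely many degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Skyrme energy of maps $\mathbb R^3\to S^3$ was known to attain its infimum only in degrees $0$ and $\pm1$. We prove that it does so in degree $\pm2$ and in infinitely many degrees, for every pion mass $m\ge0$ and without symmetry assumptions. For $m>0$, every integer is a sum of two attained degrees. We also prove that minimizers are real analytic outside a compact null set.

## 1. Results

Regard $S^3$ as the unit quaternions in $\mathbb H=\mathbb R^4$. For $P=(P_1,P_2,P_3)\in\mathbb H^3$ put
$$\Lambda P=(P_i\wedge P_j)_{i<j},\qquad W(P)=|P|^2+|\Lambda P|^2 .$$
Fix $m\ge0$. The Skyrme energy and the degree of $u\in H^1_{\rm loc}(\mathbb R^3,S^3)$ are
$$E(u)=\int W(\nabla u)+m^2|u-1|^2,\qquad \deg u=\frac1{2\pi^2}\int Ju,$$
where $Ju=\det(u,\partial_1u,\partial_2u,\partial_3u)$. Esteban and Müller [EM] proved that $\deg u\in\mathbb Z$ whenever $\int W(\nabla u)<\infty$. Let
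$$I_k=\inf\{E(u):E(u)<\infty,\ \deg u=k\},\qquad \mathcal A=\{k\in\mathbb Z: I_k\text{ is attained}\}.$$
A *minimizer* is a map attaining some $I_k$. In Skyrme's theory it models a nucleus with $k$ nucleons.

**Previous results.** For $m=0$, Esteban [E] and Lin and Yang [LY] proved that $\pm1\in\mathcal A$. For $|k|\ge2$, existence was conditional on the strict inequalities $I_k<I_l+I_{k-l}$; see [J, §1] for a recent account.

Manton, Schroers and Singer [MSS], building on work of Castillejo and Kugler, proved that two solutions attract if the orders of their leading multipoles differ by at most two. They assume Hölder continuous, decaying derivatives, and point out that this is not known for minimizers. The partial regularity theorems for quasiconvex and polyconvex integrals in [Ev, FH] concern unconstrained maps and do not cover $E$.

To my knowledge, no degree with $|k|\ge2$ was known to be attained, and no partial regularity theorem was known for minimizers.

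**Theorem 1.** *Let $m\ge0$.*

1. *$\pm2\in\mathcal A$.*
2. *Every $k\neq0$ is a sum of **distinct** nonzero $k_1,\dots,k_n\in\mathcal A$ with $I_k=\sum I_{k_i}$ and $\sum|k_i|<2|k|$. Hence $\mathcal A$ is infinite, and $\#(\mathcal A\cap[-2N,2N])\ge\log_2N$.*
3. *If $m>0$, one can take $n\le2$. Hence $\#(\mathcal A\cap[-2N,2N])\ge\sqrt N$.*
4. *If $m>0$, then $\mathcal A=\mathbb Z$ unless the singular set of some minimizer disconnects $\mathbb R^3$.*

**Theorem 2.** *Every minimizer is real analytic outside a compact set of measure zero. At infinity it tends to a constant, and all its derivatives tend to zero.*

I do not prove that $\mathcal A=\mathbb Z$ unconditionally, or that the singular set is empty.

**Method.** Auckly and Kapitanski [AK] studied the Faddeev model on closed manifolds by writing a map as a gauge transform of a reference map. The energy becomes a polynomial in a flat connection, which lives in a linear space. The homotopy class is read off from a Chern–Simons integral, which survives weak limits by the div–curl lemma.

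Our products of $S^3$-valued maps resemble this representation. We use two kinds of reference map. For regularity, the reference map is smooth and almost affine, so only a small gauge factor has to be cut off. For binding, the reference map is the possibly singular minimizer, and the gauge factor is Lipschitz and small. The main new tool is a cut-off for gauge factors that controls the quartic term. It comes from a lift to a hyperbolic branched cover of $S^3$.

## 2. Reference maps and flat connections

Write $\Lambda(P+R)=\Lambda P+M(P,R)+\Lambda R$ with $M$ bilinear. Then
$$W(P+R)\le C_K\big(W(P)+|R|^2\big)\qquad\text{if }|R|\le K. \tag{1}$$
In terms of singular values, the AM–GM inequality gives
$$W(\nabla u)\ge6|Ju|,\qquad |\Lambda\nabla u|^2\ge3|Ju|^{4/3}. \tag{2}$$

For a reference map $u$ and a gauge factor $v$, consider the flat $\operatorname{Im}\mathbb H$-valued connections $a=u^{-1}\nabla u$ and $b=(\nabla v)v^{-1}$. Since $u^{-1}\nabla(uv)v^{-1}=a+b$,
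$$\begin{aligned}W(\nabla(uv))&=W(a+b),\\ J(uv)&=\det(a+b)=Ju+Jv+O(|\Lambda a||b|+|a||\Lambda b|).\end{aligned} \tag{3}$$
Up to a constant, $\det a$ is the Chern–Simons density.

**Weak continuity.** Suppose $E(u_j)$ is bounded and $u_j\rightharpoonup u$ in $H^1_{\rm loc}$. By the div–curl lemma, wedge products of two closed forms that converge weakly in $L^2$ converge in distributions. Apply this twice, as in [AK], and use (2). We get $\Lambda\nabla u_j\rightharpoonup\Lambda\nabla u$ in $L^2$ and $Ju_j\rightharpoonup Ju$ in $L^{4/3}$. In particular, the energy on any open set is lower semicontinuous.

**Properties of a minimizer $u$.** The variations $ue^{t\eta}$ with $\eta\in C_c^\infty(\mathbb R^3,\operatorname{Im}\mathbb H)$ preserve the degree, by continuity and integrality. So (3) gives
$$\operatorname{div}DW(a)=2m^2\operatorname{Im}u \tag{4}$$
in distributions. Here $|DW(a)|\le C(|a|+W(a))\in L^1_{\rm loc}$. Left multiplication gives the same equation for $(\nabla u)u^{-1}$.

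If $u$ has energy less than $6\pi^2$ in a ball, it minimizes among *all* $S^3$-valued maps that agree with it outside that ball. Indeed, by (2), a competitor of smaller energy would change the degree by less than $1$.

**Lemma 3.** *We have $I_{k+l}\le I_k+I_l$. There is $\kappa>0$ such that $\kappa|k|\le I_k<2\kappa|k|$ for all $k\ne0$.*

*Proof.* Let $u,v$ have finite energy and degrees $k,l$. The function $y\mapsto\int|a(x)|^2|b(x-y)|^2dx$ is integrable, so it tends to $0$ along some sequence $y_j\to\infty$. Put $U_j=u\,v(\cdot-y_j)$.

The term $M(a,b(\cdot-y_j))$ tends to $0$ in $L^2$. All other cross terms in the energy and degree pair an $L^2$ function with a distant translate of another; for the mass term, use $|uv-1|=|(v-1)-(u^{-1}-1)|$. Thus $E(U_j)\to E(u)+E(v)$, and $\deg U_j=k+l$ for large $j$.

Put $s=\max(1,\frac23\sqrt m)$ and $\kappa=12\pi^2s$. By (2), $I_k\ge12\pi^2|k|$. Next, as in [H],
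$$|\Lambda\nabla u|^2+m^2|u-1|^2\ge4\sqrt m\,|u-1|^{1/2}|Ju| .$$
For continuous $F$ we have $\int F(u)Ju=k\int_{S^3}F$. To see this, take $F$ smooth with mean zero and write $F\,{\rm vol}=d\alpha$. Then $u^*\alpha\in L^1$, and $d(u^*\alpha)=u^*d\alpha$ because the forms $du^i\wedge du^j$ are closed and in $L^2$. So $\int F(u)Ju=0$.

The function $|p-1|^{1/2}$ is subharmonic on $\mathbb R^4$, so its mean on $S^3$ is at least $1$. Hence $I_k\ge8\pi^2\sqrt m\,|k|$, and the lower bound follows.

For the upper bound let $u=\cos\vartheta+\frac{x}{|x|}\sin\vartheta$ with $\vartheta=\pi(1-|x|)_+$. This map has degree $\pm1$, and
$$\int|\nabla u|^2=4\pi\big(\tfrac{\pi^2}3+1\big)<54,\qquad \int|u-1|^2=8\pi\big(\tfrac13-\tfrac2{\pi^2}\big)<3.3,$$
$$\int|\Lambda\nabla u|^2\le4\pi\Big(\pi^2+\int_0^\infty\frac{\sin^4\pi r}{r^2}dr\Big)=5\pi^3<156 .$$
Therefore $I_{\pm1}\le E(u(s\,\cdot))\le 54/s+156s+3.3m^2/s^3<227s<2\kappa$. Subadditivity finishes the proof. ∎

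## 3. Cutting off a gauge factor

We use the following elementary fact. Suppose $f$ and $q$ are approximately differentiable a.e., and $f=\Phi\circ q$ on a measurable set, with $\Phi$ $L$-Lipschitz. At a.e. point of that set, $|df(X)|\le L|dq(X)|$ for all $X$. So $df=T\circ dq$ with $\|T\|\le L$, and
$$|df(X)\wedge df(X')|\le L^2|dq(X)\wedge dq(X')| . \tag{5}$$

Let $Y$ be hyperbolic $3$-space. The next construction uses the relation between the right-angled dodecahedron and the cube that underlies Thurston's Borromean orbifolds; see [HLMW].

**Lemma 4.** *For each integer $N\ge1$ there are a map $p:Y\to S^3$, invariant under a cocompact group of isometries, and a finite union $\Gamma\subset S^3$ of Lipschitz arcs, with the following properties. The constant $C$ is independent of $N$.*

- *$\Gamma$ has length at most $CN^2$, and $p$ is $C/N$-Lipschitz.*
- *$Y$ is tiled by countably many compact sets, on each of which $p$ is injective with $CN$-Lipschitz inverse.*
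- *Over $S^3\setminus\Gamma$, the map $p$ is a covering whose local inverses are $CN$-Lipschitz.*

*Proof.* Bisect each face of the unit cube by a segment joining midpoints of opposite edges, choosing the six segments disjoint. The resulting twelve pentagons form a combinatorial dodecahedron. Barycentric subdivision gives a bi-Lipschitz homeomorphism from the regular right-angled dodecahedron $\mathcal D\subset Y$ onto the cube, taking faces to half-faces. Rescale the cube to $[0,1/N]^3$.

Let $\mathcal R$ and $\mathcal G_N$ be the reflection groups of $\mathcal D$ and of this small cube. The defining relations of $\mathcal R$ say that the generators are involutions and that reflections in adjacent faces commute. Adjacent faces of $\mathcal D$ go into equal or perpendicular faces of the cube. We therefore get a surjection $\mathcal R\to\mathcal G_N$ taking generators to generators.

Let $\mathcal G_1^+\subset\mathcal G_N$ be the orientation-preserving subgroup of $\mathcal G_1$, and let $\mathcal H\subset\mathcal R$ be its preimage. The spaces $Y/\mathcal H$ and $\mathbb R^3/\mathcal G_1^+$ consist of $2N^3$ tiles with the same face identifications, so the map of tiles identifies them. The second space is the double of the unit cube, which is bi-Lipschitz equivalent to $S^3$.

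Let $p:Y\to Y/\mathcal H\cong S^3$ be the quotient map and $\Gamma$ the image of the edges. The metric bounds hold tile by tile. Since $\mathcal H$ preserves orientation, it acts freely off the edges, which gives the covering property. ∎

**Lemma 5.** *There are absolute constants $c_0,C>0$ with the following property. Let $0<\mu\le c_0$ and let $q\in H^1(S^2,S^3)$ satisfy*
$$D:=\int|\nabla q|^2\le c_0\mu^2,\qquad L:=\int|q-1|^2\le\mu^2 .$$
*Then there is $h\in H^1(S^2\times(0,1),S^3)$ with $h(\cdot,0)=q$ and $h(\cdot,1)=1$ such that, almost everywhere,*
$$|\nabla h|\le C|\nabla q|,\qquad|\partial_1h\wedge\partial_2h|\le C|\partial_1q\wedge\partial_2q|,\qquad|\partial_th\wedge\partial_ih|\le C\mu|\nabla q|,$$
*and*
$$\iint|\partial_th|^2\le C\big(L+\mu^{-1}D^{3/2}\big).$$
*Here $\nabla=(\partial_1,\partial_2)$ is taken along $S^2$.*

*Proof.* **Lifting.** Use Lemma 4 with $\mu/2\le1/N\le\mu$. By [SU], there are smooth $q_j:S^2\to S^3$ converging to $q$ in $H^1$.

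The set of $g\in S^3$ for which $g^{-1}q_j$ meets $\Gamma$ is the image of $S^2\times\Gamma$ under $(x,\gamma)\mapsto q_j(x)\gamma^{-1}$. By the area formula, its volume is at most $C\mu^{-2}\int|\nabla q_j|^2$. For small $c_0$ and large $j$ this is less than $2\pi^2$. Choose $g_j$ outside this set. Since $S^2$ is simply connected,
$$q_j=g_j\,p(f_j),\qquad f_j:S^2\to Y,\qquad|\nabla f_j|\le C\mu^{-1}|\nabla q_j| .$$

The Poincaré inequality gives $o_j\in Y$ with $\int d(f_j,o_j)^2\le C\int|\nabla f_j|^2$. By cocompactness we may change the lifts and pass to a subsequence so that $o_j\to o$ and $g_j\to g$. Normal coordinates at $o$ define a $1$-Lipschitz map $Y\to\mathbb R^3$. In these coordinates a subsequence of $f_j$ converges, weakly in $H^1$ and a.e., to a map $f$ with $q=g\,p(f)$.

The function $\rho=d(f,o)$ satisfies $\|\rho\|_{H^1}^2\le C\mu^{-2}D$. By the Sobolev inequality,
$$\int\rho^3\le C\mu^{-3}D^{3/2}. \tag{6}$$
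Apply (5) on the preimage of each tile. In hyperbolic norms,
$$|\nabla f|\le C\mu^{-1}|\nabla q|,\qquad|\partial_1f\wedge\partial_2f|\le C\mu^{-2}|\partial_1q\wedge\partial_2q| . \tag{7}$$

**Contracting the lift.** Let $s(t)=t/(1-t)$, so that $s'=(1+s)^2$. Let $R_t:Y\to Y$ fix the unit ball about $o$, and move each point at distance $r>1$ towards $o$ by $\min(s(t),r-1)$. This map is $1$-Lipschitz, so $f_t=R_t\circ f$ also satisfies (7).

The derivative $\partial_tf_t$ vanishes a.e. outside $\{s<\rho-1\}$. On that set it is radial and has length $s'$. There $R_t$ contracts angular directions by the factor $\sinh(\rho-s)/\sinh\rho\le e^{-s}$. Hence
$$|\partial_tf_t\wedge\partial_if_t|\le(1+s)^2e^{-s}|\nabla f|\le C|\nabla f|,$$
$$\int_0^1|\partial_tf_t|^2dt=\int_0^{(\rho-1)_+}(1+s)^2ds\le\rho^3 .$$
The homotopy $g\,p(f_t)$ is absolutely continuous on almost every coordinate line. By (5)–(7), it satisfies all four required bounds.

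**The last step.** This homotopy ends at a map $\hat q$ of oscillation at most $C\mu$, with
$$\|\hat q-1\|_2^2\le C(L+\mu^{-1}D^{3/2})\le C\mu^2 .$$
Thus $|\hat q-1|\le C\mu\le\frac12$ a.e., if $c_0$ is small. The homotopy $\exp((1-t)\log\hat q)$ has time derivative at most $C|\hat q-1|$ and is a uniformly Lipschitz function of $\hat q$. So it satisfies the same bounds. Concatenate the two homotopies. ∎

## 4. Proof of Theorem 2

We use the blow-up method of [Ev], with Lemma 5 in the role of Luckhaus's interpolation lemma [Lu]. Let $u$ be a minimizer. Write $(\cdot)_B$ for the mean over $B$, and set
$$\xi_{x,r}=(\nabla u)_{B_r(x)},\qquad \mathcal U(x,r)=r+\big(W(\nabla u-\xi_{x,r})\big)_{B_r(x)} .$$

**Proposition 6.** *For each $K$ there are $\theta\in(0,\frac14)$ and $\varepsilon>0$ such that $|\xi_{x,r}|\le K$ and $\mathcal U(x,r)\le\varepsilon$ imply $\mathcal U(x,\theta r)\le\theta^{1/2}\,\mathcal U(x,r)$.*

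*Proof.* Define
$$W_\xi(P)=|P|^2+|M(\xi,P)+\Lambda P|^2,\qquad Q_\xi(P)=|P|^2+|M(\xi,P)|^2 .$$
The difference $W(\xi+P)-W_\xi(P)$ is affine in $(P,\Lambda P)$, so it is a null Lagrangian on $H^1$. Also $W_\xi\le C_KW$ for $|\xi|\le K$.

Suppose $\omega$ takes values in a linear subspace, minimizes $\int Q_\xi(\nabla\omega)$ on $B_{1/2}$ among such maps with the same trace, and has $(|\nabla\omega|^2)_{B_1}\le1$. Linear elliptic theory gives
$$\big(|\nabla\omega-(\nabla\omega)_{B_\theta}|^2\big)_{B_\theta}\le C_K\theta^2 . \tag{8}$$
Fix $\theta$ with $\theta+C_K\theta^2<\theta^{1/2}$. Suppose the conclusion fails for $x_j,r_j$ with $\lambda_j^2:=\mathcal U(x_j,r_j)\to0$. Note that $r_j\le\lambda_j^2$.

**Step 1: blow-up.** On $B_1$ put $u_j(y)=u(x_j+r_jy)$, $c_j=(u_j)_{B_1}$ and $\xi_j=\xi_{x_j,r_j}$. Define $\omega_j$ by
$$u_j=c_j+r_j\xi_jy+r_j\lambda_j\omega_j .$$
Then $\omega_j$ has mean zero, and $\big(|\nabla\omega_j|^2+\lambda_j^2|\Lambda\nabla\omega_j|^2\big)_{B_1}\le1$. Also $\|u_j-c_j\|_2\le Cr_j$.

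Along a subsequence, $\xi_j\to\xi$, $c_j\to c\in S^3$, and $\omega_j\rightharpoonup\omega$ in $H^1$. The sequence $\lambda_j\Lambda\nabla\omega_j$ is bounded in $L^2$ and tends to $0$ in $L^1$, so it tends weakly to $0$ in $L^2$.

Since $c_j\cdot\nabla u_j=(c_j-u_j)\cdot\nabla u_j$ and $|u_j|=1$, we have
$$1-|c_j|^2\le Cr_j^2,\qquad|c_j\cdot\xi_j|\le Cr_j,\qquad\|c_j\cdot\nabla\omega_j\|_1\le Cr_j/\lambda_j\to0 . \tag{9}$$
Thus $\omega$ takes values in $c^\perp$.

By Fubini and Fatou, there are $\rho\in(\frac12,1)$ and a further subsequence such that $\omega_j\to\omega$ in $L^2(\partial B_\rho)$ and
$$\int_{\partial B_\rho}|\nabla\omega_j|^2+\lambda_j^2|\Lambda\nabla\omega_j|^2\le C .$$

**Step 2: a smooth reference map.** Fix a smooth $\varphi:\overline B_\rho\to c^\perp$ and $0<\delta<\frac14$. Below, $C$ is independent of $\varphi$ and $\delta$.

Let $\varphi_j$ be the projection of $\varphi$ onto $c_j^\perp$. By (9), the length of $c_j+r_j\xi_jy+r_j\lambda_j\varphi_j$ is $1+O(r_j^2)$ in $C^1$. Normalizing it gives an $S^3$-valued map
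$$z_j=c_j+r_j\xi_jy+r_j\lambda_j\zeta_j,\qquad\zeta_j\to\varphi\ \text{ in }C^1 .$$

Write $u_j=z_jq_j$ on $\partial B_\rho$. Then $|q_j-1|=r_j\lambda_j|\omega_j-\zeta_j|$. The tangential derivatives satisfy
$$r_j^{-1}\nabla_\tau q_j=\lambda_jz_j^{-1}\nabla_\tau\omega_j+R_j,\qquad|R_j|\le\lambda_j|\nabla_\tau\zeta_j|+C|q_j-1| .$$
By (1),
$$\limsup_j\lambda_j^{-2}\int_{\partial B_\rho}W(r_j^{-1}\nabla_\tau q_j)\le CK_\varphi,\qquad K_\varphi:=1+\int_{\partial B_\rho}|\nabla_\tau\varphi|^2 .$$

**Step 3: comparison.** For large $j$, Lemma 5 applies to $q_j$ with $\mu=\delta r_j$, because $D$ and $L$ are $O(r_j^2\lambda_j^2)$. Place the resulting homotopy $h_j$ on the shell $A=B_\rho\setminus B_{\rho-\delta}$, using $t=(\rho-|y|)/\delta$. The lemma gives $\|h_j-1\|_{L^2(A)}=O(r_j\lambda_j)$ and
$$\limsup_j\lambda_j^{-2}\int_AW(r_j^{-1}\nabla h_j)\le C\delta K_\varphi+\frac C\delta\int_{\partial B_\rho}|\omega-\varphi|^2 .$$

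Let $v_j$ equal $u_j$ outside $B_\rho$, equal $z_jh_j$ on $A$, and equal $z_j$ on $B_{\rho-\delta}$. On $A$,
$$r_j^{-1}\nabla v_j-\xi_j=z_jr_j^{-1}\nabla h_j+\big[\lambda_j\nabla\zeta_j+r_j^{-1}(\nabla z_j)(h_j-1)\big].$$
The bracket is bounded, so (1) applies.

The energy of $u$ in $B_{r_j}(x_j)$ tends to zero, so $v_j$ is an admissible competitor. After rescaling, the mass terms differ by at most $2m^2\|u_j-v_j\|_1=O(r_j\lambda_j)=o(\lambda_j^2)$. Removing the null Lagrangian, we obtain
$$\limsup_j\lambda_j^{-2}\int_{B_\rho}W_{\xi_j}(\lambda_j\nabla\omega_j)\le\int_{B_\rho}Q_\xi(\nabla\varphi)+C\int_A|\nabla\varphi|^2+C\delta K_\varphi+\frac C\delta\int_{\partial B_\rho}|\omega-\varphi|^2 .$$

Let $\psi\in H^1(B_\rho,c^\perp)$ have the same trace as $\omega$. This trace lies in $H^1(\partial B_\rho)$. Let $\varphi\to\psi$ in both $H^1(B_\rho)$ and $H^1(\partial B_\rho)$, and then let $\delta\to0$. This gives
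$$\limsup_j\int_{B_\rho}|\nabla\omega_j|^2+|M(\xi_j,\nabla\omega_j)+\lambda_j\Lambda\nabla\omega_j|^2\le\int_{B_\rho}Q_\xi(\nabla\psi).$$
By weak lower semicontinuity, $\omega$ minimizes $\int_{B_\rho}Q_\xi$.

Taking $\psi=\omega$ shows that $\nabla\omega_j\to\nabla\omega$ and $\lambda_j\Lambda\nabla\omega_j\to0$ strongly in $L^2(B_\rho)$. Now (8) gives
$$\limsup_j\lambda_j^{-2}\,\mathcal U(x_j,\theta r_j)\le\theta+C_K\theta^2<\theta^{1/2},$$
a contradiction. ∎

*Proof of Theorem 2.* Successive means satisfy $|\xi_{x,\theta r}-\xi_{x,r}|\le\theta^{-3/2}\mathcal U(x,r)^{1/2}$. So if $|\xi_{x,r}|<K-1$ and $\mathcal U(x,r)$ is small enough, Proposition 6 can be iterated. It yields $\mathcal U(x,\theta^ir)\le\theta^{i/2}\mathcal U(x,r)$ for all $i$.

These hypotheses are open in $x$. By Campanato's criterion, $u$ is $C^{1,1/4}$ near $x$. They hold, for suitable $K$ and $r$, at every $L^2$-Lebesgue point of $(\nabla u,\Lambda\nabla u)$. As $E(u)<\infty$, they also hold with one fixed $r$ for all large $|x|$.

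In a chart of $S^3$, the Euler–Lagrange system is analytic. It satisfies the strict Legendre–Hadamard condition, since $W(P)-|P|^2$ is rank-one convex. Schauder theory and Morrey's theorem [M] show that $C^{1,1/4}$ solutions are analytic.

Outside a large ball, the resulting bounds on all derivatives are uniform. Since $\nabla u\in L^2$, and $u-u_\infty\in L^6$ for some constant $u_\infty$, the limits at infinity follow. ∎

If $m>0$ then $u_\infty=1$. If $m=0$ we arrange this by multiplying $u$ by a constant.

## 5. Splitting

For $m=0$, results of the following type are due to [E, LY]. We give a proof for all $m$, using a cubical decomposition as in [LY].

**Proposition 7.** *Every $k\ne0$ has a **splitting**: nonzero $k_1,\dots,k_n\in\mathcal A$ with $\sum k_i=k$ and $\sum I_{k_i}=I_k$.*

*Proof.* Let $u_j$ be a minimizing sequence. Translate each $u_j$ suitably. By Fubini, its trace on each unit lattice cube $Q$ lies in $H^1(\partial Q)$, and the numbers
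$$\varepsilon_j(Q)=\int_QW(\nabla u_j)+\int_{\partial Q}W(\nabla u_j)$$
satisfy $\sum_Q\varepsilon_j(Q)\le C$. We claim that
$$\Big|\int_QJu_j\Big|\le C\varepsilon_j(Q)^{3/2}. \tag{10}$$

By (2), only small positive $\varepsilon=\varepsilon_j(Q)$ matter. Choose $z\in S^3$ with $\int_{\partial Q}|u_j-z|^2\le C\varepsilon$. Identify $\partial Q$ with $S^2$ by a bi-Lipschitz map, and apply Lemma 5 to $z^{-1}u_j$ with $\mu=C\sqrt\varepsilon$.

This extends $u_j|_Q$ across a collar to a map $U$ that equals $z$ further out and has $\int W(\nabla U)\le C\varepsilon$. Hence $\deg U=0$. On the collar,
$$|JU|\le C|\partial_th\wedge\partial_1h|\,|\partial_2h|\le C\mu|\nabla q|^2 .$$
This proves (10).

List distinct cubes $Q_j^1,Q_j^2,\dots$ by decreasing $\varepsilon_j$, including all those with $\varepsilon_j>0$. Then $\varepsilon_j(Q^i_j)\le C/i$. Pass to a subsequence so that, for all $i,i'$, the relative position of $Q_j^i$ and $Q_j^{i'}$ is either eventually constant or tends to infinity. The first alternative divides the indices into classes.

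For each class $\alpha$, translate one of its cubes to the origin and take a weak limit $u^\alpha$ along a diagonal subsequence. Lower semicontinuity gives $\sum_\alpha E(u^\alpha)\le I_k$.

In the frame of a class, a fixed cube that is not in the class has $\varepsilon_j\to0$. So weak continuity of $J$ gives
$$2\pi^2\sum_\alpha\deg u^\alpha=\sum_i\lim_j\int_{Q^i_j}Ju_j=2\pi^2k .$$
The last step is dominated convergence, since (10) bounds the $i$-th term by $Ci^{-3/2}$.

By Lemma 3, only finitely many degrees $k_\alpha=\deg u^\alpha$ are nonzero, and
$$I_k\le\sum I_{k_\alpha}\le\sum E(u^\alpha)\le I_k .$$
So equality holds and each $u^\alpha$ is a minimizer. ∎

Say that minimizers $u,v$ **merge** if some map $U$ of degree $\deg u+\deg v$ has $E(U)\le E(u)+E(v)$. The inequality need not be strict.

## 6. The massless case

**Proposition 8.** *If $m=0$, every minimizer $u$ merges with itself.*

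*Proof.* We gauge-transform $u$ so that it maps a distant plane into an equator of $S^3$, and then reflect.

Let $\Omega=\{x_3<t\}$ and $\Omega^+=\{x_3>t\}$, with $t\to\infty$. By Theorem 2, $\ell=\log u$ is defined on $\overline{\Omega^+}$, and its $C^2$ norm there tends to zero. Put $\sigma=\int_{\Omega^+}|\nabla\ell|^2$. The energy of $u$ in $\Omega^+$ is $(1+o(1))\sigma$. Throughout, $o(\sigma)$ means $o(1)\cdot\sigma$, and $\sigma=0$ is allowed.

**The gauge factor.** Choose $\nu\in\{\mathbf i,\mathbf j,\mathbf k\}$ with
$$\sigma_\nu:=\int_{\Omega^+}|\nabla(\nu\cdot\ell)|^2\le\sigma/3 .$$
Let $Sp=p-2(p\cdot\nu)\nu$. Near $0\in\operatorname{Im}\mathbb H$ define $\Phi(y)=\log(e^{-y}e^{y+Sy})$. Then $\Phi(0)=0$ and $D\Phi(0)=S$.

Let $\eta=\Phi(\ell)$ on $\overline{\Omega^+}$, and extend $\eta$ to $\Omega$ by the Poisson integral. The boundary data are small in $C^2$, so $\|\eta\|_\infty+\|\nabla\eta\|_\infty\to0$. The Dirichlet principle, with the even reflection of $\Phi(\ell)$ as competitor, and the Sobolev inequality give
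$$\int_\Omega|\nabla\eta|^2\le(1+o(1))\sigma,\qquad\|\eta\|_6^2\le C\sigma .$$
By the mean value property, $|\eta|^2+|\nabla\eta|^2=o(\sigma)$ uniformly on each fixed ball.

**Energy in $\Omega$.** Put $U=ue^\eta$ in $\Omega$. In (3) we have $b=\nabla\eta+O(|\eta||\nabla\eta|)$. Therefore
$$\int_\Omega W(\nabla U)=\int_\Omega\Big(W(a)+DW(a)\cdot\nabla\eta+(1+o(1))|\nabla\eta|^2\Big)+\mathcal E,$$
$$|\mathcal E|\le C\int_\Omega|a|^2|\nabla\eta|^2+|DW(a)|\,|\eta|\,|\nabla\eta| .$$
A fixed large ball $B_R$ contributes $o(\sigma)$ to this error. Its complement contributes at most
$$C\big(\|a\|_{L^\infty(B_R^c)}^2+\|a\|_{L^3(B_R^c)}\big)\sigma ,$$
and the bracket tends to $0$ as $R\to\infty$. Thus $\mathcal E=o(\sigma)$.

The function $\eta$ is Lipschitz, with $\eta\in L^6$ and $\nabla\eta\in L^2$. Also $DW(a)\in L^2$ outside a ball. So $\eta$ is an admissible test function in (4), and
$$\int_\Omega DW(a)\cdot\nabla\eta=-\int_{\Omega^+}DW(a)\cdot\nabla\eta=-2\int_{\Omega^+}\nabla\ell\cdot S\nabla\ell+o(\sigma).$$
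The last integral equals $\sigma-2\sigma_\nu$. Altogether,
$$\int_\Omega W(\nabla U)\le E(u)-\sigma-2(\sigma-2\sigma_\nu)+\sigma+o(\sigma)\le E(u)-\tfrac23\sigma+o(\sigma).$$

**Reflection.** On $\partial\Omega$ we have $U=e^{\ell+S\ell}$, which is fixed by $S$. Extend $U$ to $\Omega^+$ by
$$U(x)=S\,U(x_1,x_2,2t-x_3).$$
Then $U\in H^1_{\rm loc}$, and $E(U)\le2E(u)$ for large $t$.

Both reflections reverse orientation, so $\deg U=\pi^{-2}\int_\Omega JU$. Since $b\to0$ in $L^2\cap L^\infty$, (3) shows that this tends to $2\deg u$. By integrality, $\deg U=2\deg u$ for large $t$. ∎

## 7. The massive case

Let $m>0$, let $u$ be a minimizer, and write $u=u_0+w$ with $w=\operatorname{Im}u$. Outside a ball, the Euler–Lagrange equation gives
$$\partial_i(A_{ij}\partial_jw)=Vw, \tag{11}$$
where
$$A_{ij}=(1+|\nabla u|^2)\delta_{ij}-\partial_iu\cdot\partial_ju,\qquad V=m^2u_0-A_{ij}\,\partial_iu\cdot\partial_ju .$$
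Both $A-I$ and $V-m^2$ vanish to second order in $(w,\nabla w)$.

Say that a function has *rate* $\beta$ if it and all its derivatives are $O(e^{-\beta|x|})$ at infinity. By Theorem 2, $e^{-\beta|x|}$ is a supersolution of (11) near infinity for $0<\beta<m$. The maximum principle and Schauder estimates show that $w$ has every rate $\beta<m$.

Let $\tilde w$ be a smooth function on $\mathbb R^3$ equal to $w$ outside a ball, and let $f=(m^2-\Delta)\tilde w$. By (11), if $w$ has rate $\beta$ then $f$ has rate $3\beta$. We have $\tilde w=G*f$ with $G(x)=e^{-m|x|}/(4\pi|x|)$. Define the far field
$$F_u(\theta)=\int e^{m\theta\cdot x}f(x)\,dx\in\operatorname{Im}\mathbb H,\qquad\theta\in S^2 .$$

**Lemma 9.** *If $F_u\equiv0$, then $u=1$ outside a ball.*

*Proof.* **Step 1: $w$ has every rate.** This is the Fourier division argument for Rellich-type theorems. Suppose $w$ has rate $\beta>m/2$. Then $\hat f$ is holomorphic in the tube $|\operatorname{Im}\zeta|<3\beta$ and rapidly decreasing in smaller tubes.

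The smooth quadric $\zeta\cdot\zeta+m^2=0$ meets this tube in the connected set
$$\{\xi+i\eta:\ \xi\perp\eta,\ |\eta|^2=m^2+|\xi|^2<9\beta^2\}.$$
By hypothesis, $\hat f$ vanishes on $imS^2$, a totally real submanifold of maximal dimension. So it vanishes on the whole set.

Hence $\hat f/(\zeta\cdot\zeta+m^2)$, which is the transform of $\tilde w$, is holomorphic in the tube. It is rapidly decreasing in smaller tubes, by the maximum principle on small circles in $\zeta_1$ that stay away from the two roots. Shifting contours shows that $w$ has rate $2\beta$. Now iterate.

**Step 2: unique continuation.** We use a frequency function, in the manner of Agmon and Almgren. For $t\ge t_0$, with $t_0$ large, put
$$T=A_{ij}\partial_iw\cdot\partial_jw+V|w|^2,\qquad \mathsf n=A_{3j}\partial_jw,$$
$$H(t)=\int_{x_3=t}A_{33}|w|^2,\qquad D(t)=\int_{x_3>t}T=-\int_{x_3=t}w\cdot\mathsf n .$$
Integration by parts in $x_1,x_2$ gives $H'=-2D+O(e^{-mt})H$.

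Let $Z_j=A_{3j}/A_{33}$. Equation (11) gives the Rellich identity
$$\partial_i\big(TZ_i-2(Z_l\partial_lw)\cdot A_{ij}\partial_jw\big)=O(e^{-m|x|})\,T .$$
Integrating over $\{x_3>t\}$ and using Cauchy–Schwarz,
$$-D'=2\int_{x_3=t}\frac{|\mathsf n|^2}{A_{33}}+O(e^{-mt})D\ge\frac{2D^2}H-Ce^{-mt}D .$$

Suppose $D(t_0)>0$. As long as $D>0$, we have $H>0$ and $(\log(D/H))'\le Ce^{-mt}$. So $D/H$ is bounded, and $H\ge ce^{-Ct}$. Then $D$ cannot reach zero at a finite $t$, since this would force $H(t)=0$. The lower bound on $H$ therefore holds for all $t\ge t_0$, contradicting Step 1.

Thus $w=0$ on $\{x_3>t_0\}$. The same $t_0$ works in every direction. ∎

**Proposition 10.** *Let $m>0$. Two minimizers $u,v$ merge if $F_u$ and $F_v$ both vanish identically, or if neither does.*

*Proof.* In the first case, use Lemma 9 and place the two maps so that their supports are disjoint.

In the second case we use Skyrme's product ansatz, as in [MSS]. Spatial rotations and conjugation by unit quaternions preserve energy and degree. Using them, arrange that $F_u(e_3)\cdot F_v(-e_3)>0$.

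Put $v^d=v(\cdot-de_3)$ and $U=uv^d$. By (3), $\deg U=\deg u+\deg v$ for large $d$. Let $w',\tilde w',f'$ be the translated functions belonging to $v$. The difference between the energy density of $U$ and the sum of those of $u$ and $v^d$ is
$$W(a+b)-W(a)-W(b)+2m^2w\cdot w'-2m^2(1-u_0)(1-v^d_0).$$

On $\Omega=\{x_3<d/2\}$, the map $v^d$ is smooth and close to $1$. There this difference equals
$$DW(a)\cdot\nabla w'+2m^2w\cdot w'+O\Big(\big(|a|+W(a)+|u-1|\big)\big(|w'|^2+|\nabla w'|^2\big)\Big).$$
On $\Omega$ we have $|x-de_3|\ge d/2$ and $|x|+|x-de_3|\ge d$. Since $w$ and $w'$ decay at every rate below $m$, the error integrates to $O(e^{-1.4md})$. By (4), the main terms integrate to
$$2\int_{\partial\Omega}\partial_3w\cdot w'+O(e^{-1.4md}).$$

Argue symmetrically on the other half-space, and then use Green's formula on $\Omega$. Up to errors $O(e^{-1.4md})$,
$$\begin{aligned}E(U)-E(u)-E(v)&=2\int_{\partial\Omega}(\partial_3w\cdot w'-w\cdot\partial_3w')\\&=2\int_\Omega(\tilde w\cdot f'-f\cdot\tilde w')=-2\int_{\mathbb R^3}f\cdot\tilde w' .\end{aligned}$$

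Let $f_u,f_v$ be the untranslated sources. They have every rate below $3m$. The last integral is
$$\iint f_u(x)\cdot f_v(y)\,G(x-y-de_3)\,dx\,dy=G(de_3)\big(F_u(e_3)\cdot F_v(-e_3)+o(1)\big).$$
Indeed, the region $|x|+|y|\ge d/2$ contributes $O(e^{-1.2md})$. On the rest, $G(x-y-de_3)/G(de_3)$ is at most $2e^{m(|x|+|y|)}$ and tends to $e^{m(x_3-y_3)}$, so dominated convergence applies.

Hence $E(U)<E(u)+E(v)$ for large $d$. ∎

## 8. Proof of Theorem 1

Given $k\ne0$, choose a splitting $k_1,\dots,k_n$ with $n$ minimal. Lemma 3 gives $\kappa\sum|k_i|\le I_k<2\kappa|k|$, so $\sum|k_i|<2|k|$.

For $i\neq j$, subadditivity forces $I_{k_i+k_j}=I_{k_i}+I_{k_j}$. In particular $k_i+k_j\ne0$. If minimizers of degrees $k_i$ and $k_j$ merged, the resulting map would attain $I_{k_i+k_j}$, and the splitting could be shortened. So **no two pieces merge**.

*Part 2.* By Propositions 8 and 10, every minimizer merges with itself. Hence the $k_i$ are distinct. Each of $1,\dots,N$ is thus the sum of a subset of $\mathcal A\cap[-2N,2N]$, so this set has at least $\log_2N$ elements.

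*Part 1.* For $k=2$, the number $\sum|k_i|$ is even and less than $4$. So the splitting is $(2)$ or $(1,1)$, and distinctness excludes $(1,1)$. Thus $2\in\mathcal A$. A spatial reflection gives $-2\in\mathcal A$.

*Part 3.* By Proposition 10, at most one piece has vanishing far field, and at most one has nonvanishing far field. So $n\le2$. Since $0\in\mathcal A$, each of $1,\dots,N$ is a sum of two elements of $\mathcal A\cap[-2N,2N]$. This gives the count.

*Part 4.* If $k\notin\mathcal A$, then $n=2$, and one piece $u$ has vanishing far field. By Lemma 9 and analyticity, $u=1$ on the unbounded component of its regular set. The regular set has full measure and $\deg u\ne0$, so it must have another component. ∎
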